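\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{A solution of the semilinear heat equation\\ which blows up exactly on a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the blow-up set for the Cauchy problem
$$\partial_t u=\Delta u+u^p\quad\text{in }\R^N.$$
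In all known examples this set is a smooth manifold. For every large $N$ divisible by $8$ and a suitable $p$ close to $7/3$, we construct a positive type I solution with smooth bounded initial data whose blow-up set is exactly a quadratic cone of codimension five. This cone is not even a topological manifold at its vertex. The solution is self-similar about the vertex, and it follows the ODE at every other point of the cone. The proof has two steps: \emph{a reduction to a scalar equation} near a singular steady state, and \emph{a connectedness argument} which selects a threshold solution. The main difficulty is to bound the solutions uniformly up to this threshold, although $p$ is supercritical.
\end{abstract}

\section{Introduction.}
We consider the problem
\begin{equation}\label{eq}
\partial_tu=\Delta u+u^p\ \text{ in }\R^N\times(0,T),\qquad 0\le u(\cdot,0)=u_0\in L^\infty(\R^N),
\end{equation}
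with $p>1$, and we write $\beta=\frac1{p-1}$ and $\kappa=\beta^\beta$. Suppose that the maximal existence time $T$ is finite. The \emph{blow-up set} consists of the points $x_0$ such that $u$ is unbounded in every neighborhood of $(x_0,T)$. The blow-up is of \emph{type I} if $(T-t)^\beta u$ is bounded. Each positive bounded solution of
\begin{equation}\label{prof}
\Delta w-\tfrac12y\cdot\nabla w-\beta w+w^p=0\quad\text{in }\R^N
\end{equation}
gives a self-similar type I solution $u=(T-t)^{-\beta}w(x/\sqrt{T-t})$. The constant $\kappa$ gives the ODE solution.

Few sets are known to be blow-up sets for \eqref{eq}. Merle \cite{Me} obtained arbitrary finite sets. Radial solutions can blow up on spheres (Giga and Kohn \cite{GK89}; see \cite{DNZ} for the profile). Adding dummy variables gives subspaces and cylinders. Zaag \cite{Za02} pointed out that no other configuration was known, and the list given by Merle and Zaag in \cite{MZ21} is the same.

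In the other direction, Vel\'azquez \cite{Ve} bounded the dimension of the blow-up set for Sobolev subcritical $p$. In the same range, Zaag \cite{Za02,Za06} proved that it is a $C^1$, and even $C^2$, manifold under nondegeneracy and continuity assumptions. Degenerate non-isolated points are studied in \cite{MZ21}. Merle and Zaag \cite{MZ22} constructed a solution with a cross-shaped profile, but it blows up at a single point.

For supercritical $p$, Wang, Wei and Wu \cite{WWW2} stratified the blow-up set by the symmetries of the tangent flows. In this range \eqref{prof} has nonconstant radial solutions \cite{Tr,Le,CRS}, which produce point singularities, as does the anisotropic construction of \cite{MRS}. To our knowledge, the following question has remained open for every $p$ and every $N\ge2$:

\medskip
\emph{Is the blow-up set of a solution of \eqref{eq} a manifold near each of its points?}
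\medskip

We show that the answer is no. Let $N=8b$, and identify $\R^N$ with $\mathbb H^b\times\mathbb H^b$, where $\mathbb H$ denotes the quaternions. For $x=(x',x'')$ put
$$Q(x)=\Big(|x'|^2-|x''|^2,\ 2\sum_{i=1}^b\overline{x'_i}\,x''_i\Big)\in\R\times\mathbb H=\R^5,\qquad \cC=\{x\in\R^N:Q(x)=0\}.$$
Our main result is the following.

\begin{theorem}[A solution blowing up on a cone]\label{main}
For every $\e_0>0$ there is $b_0$ with the following property. If $b\ge b_0$ and $N=8b$, there are an exponent $p$ with $|p-\frac73|<\e_0$ and a positive, bounded, smooth solution $w$ of \eqref{prof} such that, for every $T>0$, the type I solution $u=(T-t)^{-\beta}w(x/\sqrt{T-t})$ of \eqref{eq} satisfies:
\begin{itemize}
\item[$(i)$] The blow-up set: it is exactly $\cC$.
\item[$(ii)$] The local profile: for every $x_0\in\cC\setminus\{0\}$,
$$(T-t)^\beta u\big(x_0+y\sqrt{T-t},t\big)\to\kappa\quad\text{as }t\to T,$$
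locally uniformly in $y$. For $x_0=0$ the left-hand side is the nonconstant function $w(y)$.
\item[$(iii)$] The final profile: for $x\notin\cC$, we have $u(x,t)\to|x|^{-2\beta}u^*(x/|x|)$ as $t\to T$. The function $u^*$ is positive and finite on $\mathbb S^{N-1}\setminus\cC$, and it tends to $+\infty$ at $\cC$.
\end{itemize}
\end{theorem}

\begin{corollary}
In every sufficiently large dimension there are $p>1$ and a smooth, positive, bounded $u_0$ such that the blow-up set of the solution of \eqref{eq} is not a topological manifold.
\end{corollary}

Indeed, $\cC$ is the cone over the Stiefel manifold of orthonormal pairs in $\mathbb H^b$. This is an $\mathbb S^{4b-5}$-bundle over $\mathbb S^{4b-1}$, with nonzero homology in degrees $4b-5$ and $8b-6$. So the local homology of $\cC$ at $0$ is nonzero in two different degrees. The same holds for $\cC\times\R^k$, which is the blow-up set after adding $k$ dummy variables.

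\begin{remark}
The profile $w$ tends to $\kappa$ along every ray of $\cC$. Yet it is not invariant under translation in any direction, since $0$ is the only singular point of $\cC$. Thus \eqref{prof} has solutions with cylindrical ends which are not cylinders. For self-shrinking surfaces in $\R^3$, Ilmanen \cite{Il} conjectured that this cannot happen.
\end{remark}

\begin{remark}[Open questions]
The exponent $p$ is selected by the construction. It is supercritical in $\R^N$, and $7/3$ is the Sobolev exponent in the five directions normal to $\cC$. We do not know whether singular blow-up sets occur for an interval of exponents, or for subcritical $p$.
\end{remark}

The paper is organized as follows:

- In Section 2, we explain the idea and rewrite \eqref{prof} on a cylinder.

- In Section 3, we prove Theorem \ref{main}, assuming four technical statements.

- In Section 4, we prove three of them, including the reduction.

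The fourth one concerns the steady state and is proved in the Appendix.

\section{Setting of the problem}
\subsection{The main idea}
This subsection is formal and is not used in the proofs. In high dimension, the radial part of the Laplacian acts as a transport term, so that an elliptic equation behaves like a parabolic one (see Davey \cite{Da}, who follows an idea of Perelman). In the variables introduced below, \eqref{prof} becomes, as $N\to\infty$,
$$Y\partial_YW=\Delta_\zeta W-\zeta\cdot\nabla_\zeta W-\beta W+W^p,\qquad \zeta\in\R^5,\quad Y<1.$$
Here $\zeta$ is transverse to $\cC$, the end $Y=1$ is the time $T$, and the end $Y=-\infty$ is the point $x=0$.

A steady state $g(\zeta)$ corresponds to a homogeneous solution of $\Delta u+u^p=0$, which is singular at $x=0$. Suppose that the first eigenvalue at $g$ is an odd integer $j$, with eigenfunction $\psi>0$. Then there are solutions $W\approx g+aY^j\psi$, with $a>0$ free. For $Y<0$ they lie below $g$ and decay, and this removes the singularity at $x=0$. For $Y>0$ they grow and blow up at $\zeta=0$. We look for the value of $a$ for which this happens exactly at $Y=1$.

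Radial profiles were obtained from the radial singular steady state in \cite{Tr,Le,CRS}, and nonradial singular steady states appear in \cite{DGW}. A finite dimensional reduction followed by a topological argument is the scheme of \cite{BK,MZ97}. Here we apply it to the profile equation.

\subsection{Formulation of the problem}
Let $h=2/N=1/(4b)$ and $S=\mathbb S^{N-1}$. The components of $Q$ come from a Clifford system \cite{FKM}: they are harmonic, and $\nabla Q_i\cdot\nabla Q_k=4|x|^2\delta_{ik}$. For $\omega\in S$ put
$$\zeta=h^{-1/2}Q(\omega),\qquad r=|\zeta|=h^{-1/2}\sin\vartheta,\qquad 0\le\vartheta\le\pi/2.$$
By the singular value decomposition, the level sets of $r$ are the orbits of $Sp(b)\times Sp(2)$. \emph{All our functions are invariant under this group.} On such functions, $A=\frac1{2N}\Delta_S$ is given by
\begin{equation}\label{A}
\begin{aligned}
A&=\sum_{i,k}(\delta_{ik}-h\zeta_i\zeta_k)\partial_{\zeta_i}\partial_{\zeta_k}-\zeta\cdot\nabla_\zeta=(1-hr^2)\partial_r^2+\Big(\frac4r-r\Big)\partial_r\\
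&=h\big[\partial_\vartheta^2+(4\cot\vartheta-(4b-5)\tan\vartheta)\partial_\vartheta\big].
\end{aligned}
\end{equation}
The normalized surface measure $\mu$ is proportional to $r^4(1-hr^2)^{2b-3}dr$. Its density in $\zeta$ tends locally uniformly to the Gaussian one as $h\to0$.

Next, we set
$$\omega=\frac x{|x|},\qquad \sigma=\frac{|x|^2}{2N},\qquad z=\frac{T-t}\sigma,\qquad Y=1-z,\qquad \Sigma=S\times\{z>0\}.$$
A direct computation gives, for $k\ge0$,
\begin{equation}\label{conj}
(\Delta-\partial_t)\big(\sigma^{-k}f(\omega,z)\big)=\sigma^{-k-1}\cD_kf,\qquad \cD_k=A+B_k-\gamma_k,
\end{equation}
where
$$B_k=-Y\partial_Y+h\big(z^2\partial_z^2+2(k+1)z\partial_z\big),\qquad\gamma_k=k-hk(k+1).$$
Moreover, $\partial_Y\cD_k=\cD_{k+1}\partial_Y$. We omit the index when $k=\beta$. Thus $u=\sigma^{-\beta}W(\omega,z)$ solves the heat equation in \eqref{eq} for $x\neq0$ if and only if
\begin{equation}\label{W}
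\cD W+W^p=0\quad\text{in }\Sigma.
\end{equation}
In this case $u$ is self-similar, with profile $w=z^\beta W$ evaluated at $z=2N/|y|^2$.

The operator $B_k$ is self-adjoint for the probability measure $\nu_k$ proportional to $z^{2k-1/h}e^{-1/(hz)}dz$. We use the spaces $L^2_k$ and $H^1_k$ associated with $\mu\otimes\nu_k$, with
$$\|f\|_{H^1_k}^2=\int\Big(\tfrac1{2N}|\nabla_Sf|^2+hz^2f_z^2+f^2\Big)\,d\mu\, d\nu_k.$$
Cutting off in $\log z$ shows that compactly supported functions are dense in $H^1_k$. We shall need two more facts.

\medskip
- \emph{The measure.} Under $\nu_k$, the variable $1/z$ has the Gamma law with scale $h$ and shape $\frac1h-2k-1$. Hence, as $h\to0$, the density of $\xi=Y/\sqrt h$ tends locally uniformly to the Gaussian one, and each moment of $\xi$ stays bounded. For fixed $\delta>0$, the integral over $\{|Y|>\delta\}$ of a fixed power of $z+1/z$ is smaller than any power of $h$. A function which grows, with its gradient, at most like such a power belongs to $H^1_k$ for small $h$.

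\medskip
- \emph{The spectrum.} Fix an integer $j$. For $l\le j+1$ and small $h$, there is a monic polynomial $H_l(Y)$ of degree $l$ such that
$$-BH_l=\Lambda_lH_l,\qquad \Lambda_l=l-hl(l+1+2\beta).$$
These polynomials are orthogonal, so $H_l$ has exactly $l$ zeros in $\{z>0\}$. By Sturm's oscillation theorem \cite[Chapter 14]{We}, the spectrum of $-B$ below $\Lambda_{j+1}$ consists of the simple eigenvalues $\Lambda_0,\dots,\Lambda_j$. The coefficients of $B$ in the variable $\xi$ tend to those of $\partial_\xi^2-\xi\partial_\xi$. Therefore $h^{-j/2}H_j$ tends to the $j$-th Hermite polynomial of $\xi$. In particular, $H_j\to Y^j$ coefficientwise, and
\begin{equation}\label{H}
|H_j|\le C(Y^2+h)^{\frac j2},\qquad |H_j'|\le C(Y^2+h)^{\frac{j-1}2},\qquad \|H_j\|_{L^2}\asymp h^{\frac j2}.
\end{equation}

\section{Proof of the main result assuming the technical statements}
We first introduce the steady state and truncate the equation. We then describe a connected family of solutions of the truncated equation, and we select a threshold in this family. Finally, we identify the blow-up set of the threshold solution.

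\subsection{The steady state and the truncated equation}
We write $\jp r=(1+r^2)^{1/2}$.

\begin{proposition}[The steady state]\label{steady}
Let $j$ be a large odd integer, and let $h$ be small depending on $j$. There are a compact interval $I$ and a continuous family $\e\in I\mapsto(p,g)$ of smooth positive solutions of
$$Ag-\gamma g+g^p=0\quad\text{on }S,$$
such that $|p-\frac73|\le C_*/j$ with $C_*$ absolute. With $V=pg^{p-1}$, the following holds uniformly in $h$ and $\e$:
\begin{itemize}
\item[$(i)$] $g\le C$, and $V\le\frac1{10}$ for $r\ge1$. For each $R$ and small $h$, we have $g'(r)\le-c_Rr$ on $[0,R]$, with $c_R>0$.
\item[$(ii)$] The largest eigenvalue $\lambda$ of $A-\gamma+V$ lies in $[j-\frac14,j+\frac14]$, and it takes the two extreme values at the ends of $I$. Every other eigenvalue lies in $(-\infty,-\frac14]\cup[3.13,3.16]$.
\item[$(iii)$] The first eigenfunction $\psi$, normalized by $\psi=1$ at $r=0$, satisfies $c\jp r^{-j-2}\le\psi\le C\jp r^{-1}$.
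\end{itemize}
\end{proposition}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

We fix $j\ge5$ so large that $|p-\frac73|<\min(\e_0,\frac1{12})$. Then $p>2$, and $\gamma\in(0.6,0.8)$ for small $h$. The remaining parameters are chosen in the following order:
$$L\text{ large},\quad\eta\le\tfrac1{10}\text{ small},\quad a_2\text{ small},\quad\delta<\tfrac14\text{ small},\quad a_1<a_2\text{ small},\quad M\text{ large},\quad K=\frac{8M}{\eta a_1},$$
and finally $h$ small. The constants $C$ and $c$ depend only on $j,L,\eta$. The terms $O(h)$ and $o(1)$ may depend on all the parameters which precede $h$. We always require $M\ge\sup(g+1)^{p-1}$, and we put
$$\cL=\cD+V,\qquad \m=(1+1/z)\mathbf 1_{\{|Y|>\delta\}},\qquad\cK=\{r\le L,\ |Y|\le L\sqrt h\}.$$

Let $n(v)=p(g+v)_+^{p-1}-V$. We define $\cN(v)=\int_0^v\tilde n$, where
$$\tilde n=\max\big(-\eta,\min(\eta,n)\big)\ \text{ if }|Y|\le\delta,\qquad \tilde n=\min(n,\ pM\m-V)\ \text{ if }|Y|>\delta.$$
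Then
\begin{equation}\label{N}
|\partial_v\cN|\le\eta+3M\m,\qquad \cN\ge0,\qquad \cN(v)\le Cv^2\ \text{ if }|v|\le1\text{ or }|Y|\le\delta.
\end{equation}
With $F(W)=g^p+V(W-g)+\cN(W-g)$, the truncated equation is
\begin{equation}\label{tr}
\cD W+F(W)=0,\qquad\text{that is,}\qquad \cL(W-g)+\cN(W-g)=0.
\end{equation}
We always have $F(W)\le W_+^p$, and $F\ge0$ for $|Y|>\delta$. We say that the truncation is \emph{inactive} at a point if $\tilde n(W-g)=n(W-g)$ there. In this case $F(W)=W_+^p$. This happens if $|Y|\le\delta$ and $|W-g|$ is below a small constant $c$. It also happens if $|Y|>\delta$ and $W_+^{p-1}\le M\m$.

We call a potential $q$ \emph{admissible} if $|q|/(1+1/z)$ is bounded and $q\le\frac1{10}+\frac K2\m$.

\begin{lemma}[Maximum principle outside $\cK$]\label{mp}
Let $k\in\{\beta,\beta+1\}$, let $q$ be admissible, and let $O\subset\Sigma\setminus\cK$ be open. Suppose that $f\in H^1_k(O)$ is continuous on $\overline O$, that $f\le0$ on $\partial O$, and that $(\cD_k+V+q)f\ge0$ weakly on $\{f>0\}$. Then $f\le0$ in $O$.
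\end{lemma}
\begin{proof}
See Subsection \ref{bar}.
\end{proof}

Closures and boundaries are taken in $\Sigma$, so no condition is imposed at $z=0$ or $z=\infty$. By \eqref{N}, the difference quotients of $\cN$ are admissible. Hence sub- and supersolutions of \eqref{tr} can be compared in open subsets of $\{|Y|>\delta\}$.

\subsection{A connected family of solutions}
\begin{proposition}[Solutions of the truncated equation]\label{family}
There is a compact connected set $\Gamma\subset I\times[a_1,a_2]$ which meets both $\{a=a_1\}$ and $\{a=a_2\}$, with the following property. To each $(\e,a)\in\Gamma$ corresponds a positive solution $W\in H^1$ of \eqref{tr}. It depends continuously on $(\e,a)$, locally uniformly on $\Sigma$, and it satisfies:
\begin{itemize}
\item[$(i)$] $\frac a2\psi\le W-g\le2a\psi$ on $\{Y=\delta\}$.
\item[$(ii)$] The truncation is inactive on $\{Y\le\delta\}$, and $W=O(z^{-\iota})$ as $z\to\infty$ for some $\iota>0$.
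\end{itemize}
\end{proposition}
\begin{proof}
See Subsection \ref{red}.
\end{proof}

We introduce the closed set
$$\Gamma_0=\{(\e,a)\in\Gamma:\ W^{p-1}\le M\m\text{ on }\{Y>\delta\}\}.$$
On $\Gamma_0$, the function $W$ solves the true equation \eqref{W}. The next statement is the key estimate, because $M_0$ does not depend on $M$.

\begin{proposition}[A priori estimates]\label{apriori}
There is $M_0$, depending only on the parameters which precede $M$, such that for every point of $\Gamma_0$:
\begin{itemize}
\item[$(i)$] $w=z^\beta W$ extends to a positive, bounded, smooth solution of \eqref{prof}. The function $W$ and its derivatives of order at most two grow at most like a fixed power of $z+1/z$.
\item[$(ii)$] $W_\vartheta<0$ for $0<\vartheta<\pi/2$.
\item[$(iii)$] $W_Y>0$ and $zW^{p-1}\le M_0$ on $\{Y\ge\delta\}$.
\end{itemize}
\end{proposition}
\begin{proof}
See Subsection \ref{ape}.
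\end{proof}

From now on we take $M>M_0$.

\subsection{Existence of a threshold solution}
\begin{lemma}[A boundedness criterion]\label{crit}
Consider a point of $\Gamma$. Let $z_1\le\frac14$ and $C_0=\max_SW(\cdot,z_1)$. If $z_1(2C_0)^{p-1}\le\frac14$, then $W\le2C_0$ for $z\le z_1$.
\end{lemma}
\begin{proof}
The function $\overline W=C_0(2-z/z_1)$ satisfies $\cD\overline W+F(\overline W)\le-\frac{3C_0}{4z_1}+(2C_0)^p<0$ for $z<z_1$. We conclude by comparison.
\end{proof}

\begin{proposition}[The threshold]\label{thr}
There is a point of $\Gamma_0$ for which $W$ is unbounded.
\end{proposition}
\begin{proof}
Let $\Gamma_1$ be the set of points of $\Gamma_0$ for which $W$ is bounded.

\medskip
\emph{- $\Gamma_1$ contains the points with $a=a_1$.} On $\{Y\ge\delta\}$ we have $\cL(Y^{2j}\psi)=(\lambda-2j+O(h))Y^{2j}\psi$. By \eqref{N}, there is therefore a small constant $\eta_1<a_2$, independent of $\delta$ and $M$, such that $\eta_1\psi\le1$ and $g+\eta_1Y^{2j}\psi$ is a supersolution there. We choose $a_1=\frac12\eta_1\delta^{2j}$. Proposition \ref{family}$(i)$ and comparison give $W\le g+1$ on $\{Y\ge\delta\}$, which proves the claim.

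\medskip
\emph{- $\Gamma_0$ contains no point with $a=a_2$.} On $\{Y\ge\delta\}$ we have $\cL(Y\psi)=\big((\lambda-1)Y+O(h)\big)\psi\ge0$. Since $\cN\ge0$, comparison gives $W\ge g+\frac{a_2}{2\delta}Y\psi$ there. So $\bar W(z)=\int_SW\,d\mu$ satisfies
$$\bar W\ge c\,a_2/\delta\quad\text{on }(\tfrac14,\tfrac34).$$
If $W$ solves \eqref{W}, Jensen's inequality gives $(B-\gamma)\bar W+\bar W^p\le0$. Fix a nonzero $\chi\in C_c^\infty(\frac14,\frac34)$ with $0\le\chi\le1$, and test against $\chi^4dz$. Since $p>2$, we obtain
$$\int\bar W^p\chi^4\le C\int\bar W\chi^2\le C\Big(\int\bar W^p\chi^4\Big)^{1/p}.$$
Hence $a_2/\delta\le C$. We choose $\delta$ so small that this is false.

\medskip
\emph{- $\Gamma_1$ is open in $\Gamma$.} At a point of $\Gamma_1$, the hypothesis of Lemma \ref{crit} holds with strict inequality for some small $z_1$. It then holds at nearby points. At these points $W$ is bounded and $zW^{p-1}\le\frac14$ on $\{z\le z_1\}$. On the compact set $\{z_1\le z\le1-\delta\}$, the inequality $zW^{p-1}<M$ follows from Proposition \ref{apriori}$(iii)$ and continuity. So the nearby points belong to $\Gamma_1$.

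\medskip
Since $\Gamma$ is connected, $\Gamma_1$ is not closed. Its closure lies in $\Gamma_0$, and the proposition follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Let $W=W(\vartheta,z)$ be given by Proposition \ref{thr}, and let $u=\sigma^{-\beta}W$. By Proposition \ref{apriori}$(i)$, $u$ is a self-similar type I solution of \eqref{eq}.

\medskip
\emph{- Every point of $\cC$ is a blow-up point.} The function $W$ is bounded on $\{z\ge z_1\}$ for each $z_1>0$. Hence the hypothesis of Lemma \ref{crit} fails for every $z_1\le\frac14$. The maximum of $W(\cdot,z)$ is attained at $\vartheta=0$, so
\begin{equation}\label{low}
z\,\big(2W(0,z)\big)^{p-1}>\tfrac14\quad\text{for }z\le\tfrac14.
\end{equation}
Thus $u$ blows up on $\cC\setminus\{0\}$, and also at $0$ since the blow-up set is closed.

\medskip
\emph{- There is no other blow-up point.} We adapt an argument of Friedman and McLeod \cite{FM}. As $W$ decreases in $\vartheta$, it suffices to bound $W(\vartheta_1,\cdot)$ for each $\vartheta_1\in(0,\frac\pi2)$. Suppose that it is unbounded. By monotonicity in both variables, $W\to\infty$ as $z\to0$, uniformly on $J=[\vartheta_1/2,\vartheta_1]$.

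Differentiating \eqref{W} and using \eqref{A}, we find
\begin{equation}\label{Wth}
(\cD+pW^{p-1}-q_0)W_\vartheta=0,\qquad q_0=h\Big(\frac4{\sin^2\vartheta}+\frac{4b-5}{\cos^2\vartheta}\Big)>0.
\end{equation}
Let $d(\vartheta)\ge0$ be the first Dirichlet eigenfunction of $A$ on $J$, with $Ad=-\lambda_Jd$ and $4h|d'|\le1$. For $0<\eta'\le1$ put $f=W_\vartheta+\eta'dW^2$. We have $\cD(W^2)\ge-2W^{p+1}$ and $W_\vartheta=f-\eta'dW^2$. Therefore
$$\big(\cD+pW^{p-1}-q_0-4\eta'hd'W\big)f\ge\eta'dW^2\big[(p-2)W^{p-1}-q_0-\lambda_J-W\big].$$
Since $p>2$, there is a small $z_1$ such that $W\ge1$ and the bracket is positive on $J\times(0,z_1]$. On this set, the potential on the left is at most $(p+1)W^{p-1}\le4M\m$, so Lemma \ref{mp} applies.

We have $f<0$ at the ends of $J$, and also on $\{z=z_1\}$ if $\eta'$ is small. Hence $f\le0$, that is, $\partial_\vartheta(1/W)\ge\eta'd$. Integrating over $J$ gives $1/W(\vartheta_1,z)\ge\eta'\int_Jd$ for $z\le z_1$. This is a contradiction, and item $(i)$ is proved. In particular, $w$ is not constant.

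\medskip
\emph{- The final profile.} For $\vartheta>0$, the function $W(\vartheta,z)$ increases to a finite limit as $z\downarrow0$. For each small $z$, this limit is at least $W(\vartheta,z)$. So it tends to $\infty$ as $\vartheta\to0$, by \eqref{low}. This is item $(iii)$.

\medskip
\emph{- The local profile.} Let $x_0\in\cC\setminus\{0\}$. We use the following consequence of the energy identity of Giga and Kohn \cite{GK85}, valid for type I solutions and all $p>1$. Every sequence $t_n\to T$ has a subsequence along which $(T-t)^\beta u(x_0+y\sqrt{T-t},t)$ converges in $C^2_{loc}$ to a bounded solution $w_\infty$ of \eqref{prof}.

By \eqref{low}, $w_\infty(0)>0$. Since $u_t=\sigma^{-\beta-1}W_Y>0$ near $(x_0,T)$, the function $P=\beta w_\infty+\frac12y\cdot\nabla w_\infty$ is nonnegative, and $P(0)>0$. We now argue as in \cite{WWW1}. The operator $\cL_\infty=\Delta-\frac12y\cdot\nabla-\beta+pw_\infty^{p-1}$ satisfies $\cL_\infty P=P$. Hence $P>0$, and $\cL_\infty\le1$ in $L^2(e^{-|y|^2/4}dy)$. Since $\cL_\infty w_\infty=(p-1)w_\infty^p$, we obtain, with this weight,
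$$\int|\nabla w_\infty|^2+\beta\int w_\infty^2=\int w_\infty^{p+1}\le\beta\int w_\infty^2.$$
So $w_\infty\equiv\kappa$. This proves item $(ii)$ and Theorem \ref{main}.\hfill$\square$

\section{Reduction to a scalar equation and a priori estimates}
\subsection{A barrier, and the proof of Lemma \ref{mp}}\label{bar}
For $l\in\{2j-1,2j\}$ we put
$$\rho=\frac{(Y^2+h)^{1/2}}\delta,\qquad\rho_0=\frac{\sqrt h}\delta,\qquad\Phi_l=\rho^l\psi+\rho_0^l.$$
We also fix a smooth function $\theta(z)\ge0$, independent of $h$, with the following properties:
$$\theta=0\ \text{ for }|Y|\le\tfrac\delta2,\qquad\theta\le1\ \text{ for }|Y|\le\delta,\qquad Y\theta_Y\ge K\m,$$
and $z\theta_z$, $z^2\theta_{zz}$ are bounded. To construct it, let the slope rise quickly just before $|Y|=\delta$, and take a large multiple of $|\log z|$, plus a constant, near both ends. Our barrier is $\Omega_l=e^\theta\Phi_l$.

\begin{lemma}[The barrier]
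There is $L$, depending only on $j$, such that the following holds for small $h$. If $k\in\{\beta,\beta+1\}$ and $q$ is admissible, then
\begin{equation}\label{barrier}
(\cD_k+V+q)\Omega_l\le-\big(\tfrac1{10}+\tfrac K2\m\big)\Omega_l\quad\text{in }\Sigma\setminus\cK.
\end{equation}
Moreover,
\begin{equation}\label{hardy}
K\int\m f^2\,d\mu\,d\nu_k\le\|f\|_{H^1_k}^2\quad\text{for all }f\in H^1_k.
\end{equation}
\end{lemma}
\begin{proof}
Since $z^2\le2+2Y^2$, we have
$$B_k\rho^l\le\Big(-l+\frac{Ch}{Y^2+h}+C\sqrt h\Big)\rho^l.$$
As $l-\lambda\ge3$ and $\gamma_k\ge\gamma$, it follows that $(\cD_k+V)(\rho^l\psi)\le-\rho^l\psi+C\rho_0^l\psi$. Also $V-\gamma_k\le-\frac12$ for $r\ge1$. Therefore
$$(\cD_k+V)\Phi_l\le-\rho^l\psi-\tfrac12\rho_0^l+C\big(\psi+\mathbf 1_{\{r\le1\}}\big)\rho_0^l.$$
By Proposition \ref{steady}$(iii)$, the last term is at most $\frac14\rho_0^l$ when $r$ exceeds some constant $R$. When $r\le R$ and $|Y|\ge L\sqrt h$, we have $\rho\ge L\rho_0$, so this term is at most $\frac12\rho^l\psi$ if $L\ge R$ is large. Thus $(\cD_k+V)\Phi_l\le-\frac14\Phi_l$ outside $\cK$.

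Next, $B_ke^\theta=(-Y\theta_Y+O(h))e^\theta$. The cross term $2hz^2\theta_z\partial_z\Phi_l$ is $O(h)\Phi_l$, because $\theta$ vanishes near $Y=0$. This gives \eqref{barrier}.

Finally, we recall Barta's inequality. For every positive $C^2$ function $\Theta$ and every compactly supported $f\in H^1_k$,
\begin{equation}\label{barta}
\int\frac{-(A+B_k)\Theta}\Theta f^2\le\|f\|_{H^1_k}^2-\|f\|_{L^2_k}^2.
\end{equation}
It follows by expanding the integral of $\Theta^2|\nabla(f/\Theta)|^2$. Taking $\Theta=e^\theta$ and using density, we obtain \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mp}]
The function $\tilde f=f_+\mathbf 1_O$ is a limit in $H^1_k$ of functions with compact support in $O\cap\{f>0\}$. By \eqref{hardy}, the quadratic form of $-(\cD_k+V+q)$ is continuous on $H^1_k$. Testing the inequality for $f$ shows that this form is nonpositive at $\tilde f$. By \eqref{barrier} and \eqref{barta}, it is at least $\frac1{10}\|\tilde f\|^2_{L^2_k}$. Hence $\tilde f=0$.
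\end{proof}

\subsection{Proof of Proposition \ref{family}}\label{red}
Put $Z=\delta^{-j}H_j(Y)\psi$. Then $\cL Z=(\lambda-\Lambda_j)Z$, and by \eqref{H},
\begin{equation}\label{Z}
|Z|\le C\rho^j\psi,\qquad|Z_Y|\le C\delta^{-1}\rho^{j-1}\psi,\qquad\|Z\|_{L^2}\asymp\|Z\|_{H^1}\asymp\rho_0^j.
\end{equation}
For $(\e,a)\in I\times[a_1,a_2]$, we look for $W=g+aZ+\phi$, where
\begin{equation}\label{proj}
\cL\phi+\cN(aZ+\phi)=\tau Z,\qquad\phi\in H^1,\quad\phi\perp Z,\quad\tau\in\R.
\end{equation}

\emph{Step 1: The projected problem.} The spectrum of $\cL$ consists of the sums of an eigenvalue of $A-\gamma+V$ and a point of the spectrum of $B$. By Proposition \ref{steady}$(ii)$ and Subsection 2.2, the spectrum of $\cL$ on $Z^\perp$ stays at distance at least $\frac1{10}$ from $0$. Since $V\le C$, the inverse of $\cL$ on $Z^\perp$ has norm at most $C$ from $H^{-1}$ to $H^1$. This constant depends only on $j$.

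By \eqref{N} and \eqref{hardy}, the map $\phi\mapsto\cN(aZ+\phi)$ is globally Lipschitz from $H^1$ to $H^{-1}$, with constant $\eta+3M/K\le2\eta$. For small $\eta$, the contraction principle gives a unique solution of \eqref{proj}, with $\|\phi\|_{H^1}\le C\|\cN(aZ)\|_{L^2}$.

By \eqref{N} and \eqref{Z}, the region $\{|Y|\le\delta\}$ contributes at most $Ca^2\rho_0^{2j}$ to the last norm. The remaining region contributes less than any power of $h$. Since $\tau=\langle\cN(aZ+\phi),Z\rangle/\|Z\|^2_{L^2}$, we obtain
\begin{equation}\label{L2}
\|\phi\|_{H^1}\le Ca^2\rho_0^{2j},\qquad|\tau|\le Ca^2\rho_0^j.
\end{equation}

\emph{Step 2: Pointwise estimates.} Write $\cN(aZ+\phi)=\cN(aZ)+q\phi$, where $|q|\le\eta+3M\m$. Then $q$ is admissible, and
\begin{equation}\label{src}
(\cL+q)\phi=\tau Z-\cN(aZ),\qquad|\tau Z-\cN(aZ)|\le Ca^2\Big(1+\frac M{a_1}\m\Big)\Phi_{2j}.
\end{equation}
Consider the set $\{r\le2L,\ |\xi|\le2L\}$, in the six variables $(\zeta,\xi)$. There the operator is uniformly elliptic with bounded coefficients, and $\mu\otimes\nu$ is comparable to the Lebesgue measure. All of this is uniform in $h$. Interior estimates and \eqref{L2} give
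\begin{equation}\label{core}
|\phi|+|\phi_\xi|\le Ca^2\rho_0^{2j}\quad\text{on }\cK.
\end{equation}
We apply Lemma \ref{mp} to $\pm\phi-Ca^2\Omega_{2j}$ in $\Sigma\setminus\cK$, using \eqref{barrier}, \eqref{src} and $K\ge M/a_1$. This yields
\begin{equation}\label{point}
|\phi|\le Ca^2\Omega_{2j}\quad\text{in }\Sigma.
\end{equation}

\emph{Step 3: The scalar equation.} For fixed $h$, the pair $(\phi,\tau)$ depends continuously on $(\e,a)$. Indeed, take a convergent sequence of parameters. By \eqref{L2}, \eqref{point} and elliptic estimates, a subsequence of the solutions converges in $C^1_{loc}(\Sigma)\times\R$. The limit lies in $H^1$ by Fatou's lemma, and it is orthogonal to $Z$ by dominated convergence. So it is the unique solution of \eqref{proj}.

The function $W$ solves \eqref{tr} if and only if
\begin{equation}\label{scalar}
\lambda-\Lambda_j+\tau/a=0.
\end{equation}
By \eqref{L2}, the left-hand side equals $\pm\frac14+o(1)$ at the two ends of $I$. A continuous function on a rectangle with opposite signs on two opposite sides vanishes on a compact connected set which joins the other two sides. We take this set as $\Gamma$.

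\medskip
\emph{Step 4: The region $\{Y\le\delta\}$.} For $|Y|\le\delta$ we have $\rho\le2$ and $\theta\le1$. Hence
\begin{equation}\label{small}
|W-g|\le Ca\rho^j\le Ca_2\quad\text{on }\{|Y|\le\delta\},
\end{equation}
and the truncation is inactive there if $a_2$ is small. In particular, $-\cD W=F(W)\ge0$ in all of $\Sigma$. Testing with $W_-$ gives $W\ge0$, and the strong maximum principle gives $W>0$.

Since $r\le h^{-1/2}$, we have $\psi\ge ch^{(j+2)/2}$. As $j>3$, this implies $\rho_0^{2j-1}\le\psi$ for small $h$. Therefore
\begin{equation}\label{edge}
\Omega_l\le C\psi\quad\text{on }\{|Y|=\delta\}.
\end{equation}
Since $j$ is odd, $Z=(\pm1+o(1))\psi$ on $\{Y=\pm\delta\}$. For small $a_2$ we deduce that
$$\tfrac a2\psi\le\pm(W-g)\le2a\psi\quad\text{on }\{Y=\pm\delta\}.$$
The upper sign gives item $(i)$.

The lower sign gives $W\le\alpha g$ on $\{Y=-\delta\}$, for some $\alpha\in(0,1)$ which depends on $h$. For $0<\iota\le1$, put $\overline W=\alpha g\,(z/(1+\delta))^{-\iota}$. Since $Bz^{-\iota}\le2\iota z^{-\iota}$, we have
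$$\cD\overline W+\overline W^p\le\big(2\iota-(1-\alpha^{p-1})g^{p-1}\big)\overline W\le0\quad\text{on }\{Y\le-\delta\}$$
if $\iota$ is small. By comparison, $W\le\overline W\le g$ there. This proves item $(ii)$.\hfill$\square$

\subsection{Proof of Proposition \ref{apriori}}\label{ape}
We fix a point of $\Gamma_0$. The truncation is then inactive everywhere, so $q=pW^{p-1}-V$ satisfies $|q|\le\eta+3M\m$ and is admissible.

\medskip
\emph{- Proof of $(i)$.} The function $w=z^\beta W$ solves \eqref{prof} for $y\ne0$, and it is bounded away from $y=0$. Near $y=0$, Proposition \ref{family}$(ii)$ gives $w\le C_h|y|^{-2\beta+2\iota}$. Interior estimates then give $|\nabla w|\le C_h|y|^{-2\beta-1}$. As $N$ is large, $w\in H^1_{loc}(\R^N)$ is a weak solution across the origin. The potential $w^{p-1}$ lies in $L^s_{loc}$ for some $s>N/2$. Hence $w$ is bounded, and then positive and smooth, near $0$.

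This also bounds the derivatives of $W$ as $z\to\infty$. For $z\to0$, we apply the parabolic Schauder estimates to $u$, and then to $u_t$, on cylinders of radius $\frac12\sqrt{T-t}$ centered at points with $\sigma=1$. This gives the polynomial bounds. In particular, the functions to which we apply Lemma \ref{mp} below belong to $H^1_k$.

\medskip
\emph{- Proof of $(ii)$.} By \eqref{small} and Schauder estimates in $(\zeta,\xi)$, we have $\|W-g\|_{C^2(\cK)}\le C\rho_0^j=o(1)$. Since $W-g$ is radial in $\zeta$, Proposition \ref{steady}$(i)$ gives $W_r\le-\frac12c_Lr$ on $\cK$.

The function $W_\vartheta$ is locally Lipschitz on $\Sigma$, and it vanishes at $\vartheta=0$ and $\vartheta=\pi/2$. By \eqref{Wth}, we have $(\cD+pW^{p-1})W_\vartheta\ge0$ where $W_\vartheta>0$. Lemma \ref{mp} gives $W_\vartheta\le0$. The strong maximum principle for \eqref{Wth} makes this inequality strict for $0<\vartheta<\pi/2$.

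\medskip
\emph{- The sign of $W_Y$ on $\{Y=\delta\}$.} Since $\partial_Y\cD=\cD_{\beta+1}\partial_Y$, we have
\begin{equation}\label{WY}
(\cD_{\beta+1}+pW^{p-1})W_Y=0,\qquad(\cD_{\beta+1}+pW^{p-1})\phi_Y=-a(\lambda-\Lambda_j+q)Z_Y.
\end{equation}
By \eqref{L2} and \eqref{scalar}, $|\lambda-\Lambda_j|\le Ca\rho_0^j$. By \eqref{small}, $|q|\le Ca\rho^j$ for $|Y|\le\delta$. Together with \eqref{Z}, this bounds the last right-hand side by
$$Ca^2\delta^{-1}\Big(1+\frac M{a_1}\m\Big)\Phi_{2j-1}.$$
On $\cK$, estimate \eqref{core} reads $|\phi_Y|\le Ca^2\delta^{-1}\rho_0^{2j-1}$. As in Step 2 above, we deduce that $|\phi_Y|\le Ca^2\delta^{-1}\Omega_{2j-1}$ in $\Sigma$. On $\{Y=\delta\}$ we have $Z_Y=(j+o(1))\psi/\delta$. So \eqref{edge} gives, for small $a_2$,
\begin{equation}\label{sign}
W_Y\ge a\psi/\delta\quad\text{on }\{Y=\delta\}.
\end{equation}

\emph{- Proof of $(iii)$.} We use a weighted form of the inequality $u_t\ge cu^p$ of \cite{FM}. We have $A\jp r^{j+2}\le C\jp r^{j+2}$, and $B_0Y^\ell=(-\ell+O(h))Y^\ell$ on $\{Y\ge\delta\}$. Hence, for a constant $\ell$ depending only on $j$, the function
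$$E=\jp r^{j+2}(Y/\delta)^\ell$$
satisfies $\cD_0E\le0$ on $\{Y\ge\delta\}$. By \eqref{conj}, this means that $(\Delta-\partial_t)E\le0$.

The function $(u,E)\mapsto u^pE^{1-p}$ is convex, and it decreases in $E$. Therefore
$$(\Delta-\partial_t)(u^pE^{1-p})\ge pu^{p-1}E^{1-p}(\Delta-\partial_t)u=-pu^{p-1}\cdot u^pE^{1-p}.$$
Since $u^p=\sigma^{-\beta-1}W^p$, this says that
$$(\cD_{\beta+1}+pW^{p-1})(W^pE^{1-p})\ge0\quad\text{on }\{Y>\delta\}.$$
On $\{Y=\delta\}$ we have $W^pE^{1-p}\le C\jp r^{-j-2}\le C\psi$. By \eqref{WY}, \eqref{sign} and Lemma \ref{mp}, we conclude that
$$W_Y\ge\frac{ca_1}\delta\,W^pE^{1-p}>0\quad\text{on }\{Y\ge\delta\}.$$
At $r=0$ we have $E\le\delta^{-\ell}$. Hence $\partial_z\big(W(0,z)^{1-p}\big)\ge1/M_0$ for $0<z\le1-\delta$, where $M_0=Ca_1^{-1}\delta^{-2\ell}$. Integrating from $z=0$ gives $zW(0,z)^{p-1}\le M_0$. By item $(ii)$, the same bound holds for every $\vartheta$.\hfill$\square$

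\appendix
\section{Construction of the steady state}\label{app}
We prove Proposition \ref{steady}. The solution is a bubble concentrated along $\cC\cap S$, obtained by a reduction in weighted supremum norms as in \cite{dPFM}. Put $s=r/\e$ and $g=\e^{-2\beta}G(s)$. The equation becomes
\begin{equation}\label{G}
A_\e G-\e^2\gamma G+G^p=0,\qquad A_\e=\e^2A=\Delta-\e^2(hs^2\partial_s^2+s\partial_s).
\end{equation}
In this appendix, $\Delta=\partial_s^2+\frac4s\partial_s$ is the radial Laplacian of $\R^5$. The operator $A_\e$ is self-adjoint for $dm=s^4(1-h\e^2s^2)^{2b-3}ds$. Let
$$U=(1+s^2/15)^{-3/2},\qquad\cS U=\tfrac32U+sU'=\tfrac32\,\frac{15-s^2}{15+s^2}\,U.$$
Then $\Delta U+U^{7/3}=0$ and $(\Delta+\frac73U^{4/3})\cS U=0$. We also put $\varpi=\jp s^{-1}+\e$ and $\|f\|_k=\sup|f|/\varpi^k$. In Steps 1 to 4, the parameters $\e$ and $h$ are small independently of each other, and all constants are absolute.

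\medskip
\emph{Step 1: Barriers.} For $\alpha\in\{1,\frac52\}$ we have $\Delta\jp s^{-\alpha}\le-\alpha(3-\alpha)\jp s^{-\alpha-2}$. The other terms of $A_\e\jp s^{-\alpha}$ are $O(\e^2\jp s^{-\alpha})$. By Young's inequality, $\Theta_\alpha=\jp s^{-\alpha}+C\e^\alpha$ satisfies $(A_\e-\frac14\e^2)\Theta_\alpha\le-c\varpi^{\alpha+2}$ when $C$ is large. Hence, for every $C_0$, there is $R$ such that, for small $\e$,
\begin{equation}\label{Th}
\big(A_\e-\tfrac14\e^2+C_0\varpi^{7/2}\big)\Theta_\alpha\le-\tfrac c2\varpi^{\alpha+2}\quad\text{for }s\ge R.
\end{equation}
These functions are smooth on $S$. The maximum principle therefore holds for this operator on $\{s\ge R\}$, whose only boundary is $\{s=R\}$.

\medskip
\emph{Step 2: The linear problem.} Let $\gamma_*$ be the value of $\gamma$ for $p=\frac73$. We claim that the problem
\begin{equation}\label{lin}
\big(A_\e-\e^2\gamma_*+\tfrac73U^{4/3}\big)\varphi+e\,U^{7/3}\log U=f,\qquad\varphi(0)=0,
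\end{equation}
has a unique solution $(\varphi,e)$ with $e\in\R$, and that $\|\varphi\|_1+|e|\le C\|f\|_3$. The problem is Fredholm of index zero, so it suffices to prove the estimate.

If it fails, there is a sequence $(\e,h)\to0$ along which $\|\varphi\|_1+|e|=1$ and $\|f\|_3\to0$. By \eqref{Th},
$$\|\varphi\|_1\le C\big(\sup_{s\le R}|\varphi|+|e|+\|f\|_3\big).$$
So a subsequence converges locally to a pair $(\varphi,e)\ne(0,0)$ such that
$$\big(\Delta+\tfrac73U^{4/3}\big)\varphi+e\,U^{7/3}\log U=0,\qquad\varphi(0)=0,\qquad|\varphi|+s|\varphi'|\le C\jp s^{-1}.$$
We multiply by $\cS U=O(s^{-3})$ and integrate over $\R^5$. The boundary terms vanish. By scaling,
$$\int U^{7/3}(\log U)\,\cS U=\tfrac9{20}\int U^{10/3}\neq0.$$
Hence $e=0$. Then $\varphi=0$ by uniqueness for the ODE, which is a contradiction.

\medskip
\emph{Step 3: The nonlinear problem.} We put $G=U+\varphi$ and $p=\frac73+e$, and we replace $G^p$ by $G_+^p$. Then \eqref{G} is \eqref{lin} with
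$$f=\e^2(hs^2U''+sU'+\gamma_*U)-\mathcal R,$$
$$\mathcal R=(U+\varphi)_+^p-U^{7/3}-\tfrac73U^{4/3}\varphi-e\,U^{7/3}\log U-\e^2(\gamma-\gamma_*)(U+\varphi).$$
The first term of $f$ has norm $O(\e^2)$, and $\mathcal R$ vanishes at $(\varphi,e)=(0,0)$. On a ball $\|\varphi\|_1+|e|\le C_1\e^2$ we have $U+|\varphi|\le C\varpi^3$ and $p-2\ge\frac14$. Consequently,
$$|\partial_\varphi\mathcal R|\le C\big(\varpi^{3/4}|\varphi|+|e|\varpi^3+\e^2|e|\big)\le C\e\varpi^2,\qquad|\partial_e\mathcal R|\le C\e^2\varpi^3.$$
The contraction principle gives a solution, which is continuous in $\e$ for fixed $h$. It is positive by the maximum principle, and hence smooth. It satisfies
\begin{equation}\label{Gest}
G(0)=1,\qquad|p-\tfrac73|\le C\e^2,\qquad|G-U|\le C\e^2\varpi,\qquad G\le C\varpi^3,\qquad G^{p-1}\le C\varpi^{7/2}.
\end{equation}
In particular, $V\le C\e^{3/2}\le\frac1{10}$ for $r\ge1$. Interior estimates on dyadic annuli also give
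\begin{equation}\label{Gder}
|G|+s|G'|+s^2|G''|\le C\jp s^{-3}\quad\text{for }s\le2/\e.
\end{equation}

\emph{Step 4: The spectrum.} Let $\mathcal M=A_\e-\e^2\gamma+pG^{p-1}$. Consider any sequence $(\e,h)\to0$ with eigenpairs
$$\mathcal M\chi=\e^2\lambda'\chi,\qquad\chi(0)=1,\qquad\lambda'\ge-\tfrac14.$$
The numbers $\e^2\lambda'$ are bounded, so $\chi$ is bounded on $[0,R]$. By \eqref{Th}, $|\chi|\le C\varpi^{5/2}$. Along a subsequence, $\e^2\lambda'\to e_*\ge0$ and $\chi\to\chi_*$ locally, where $(\Delta+\frac73U^{4/3})\chi_*=e_*\chi_*$.

The function $\cS U$ has exactly one zero. So $\Delta+\frac73U^{4/3}$ has exactly one positive radial eigenvalue $e_0$, and its eigenfunction is positive. There are two cases.

\medskip
+ If $e_*>0$, then $e_*=e_0$ and $\chi_*>0$. Hence $\chi>0$ on $[0,R]$, and everywhere by \eqref{Th}. Thus $\lambda'$ is the largest eigenvalue.

\medskip
+ If $e_*=0$, then $\chi_*=\frac23\cS U$ changes sign, so $\lambda'$ is not the largest eigenvalue. Let $G_1=2\beta G+sG'$. Applying $2\beta+2+s\partial_s$ to \eqref{G}, we find
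$$\mathcal MG_1=2\e^2(hs^2G''+sG'+\gamma G).$$
Let $\chi_0$ be a smooth cut-off, equal to $1$ on $[0,1]$ and supported in $[0,2]$. We test the equation for $\chi$ against $\chi_0(\e s)G_1\,dm$. By \eqref{Gder}, the commutator with the cut-off is $O(\e^5)$ and is supported where $s\asymp1/\e$. So it contributes $O(\e^{5/2})$. After division by $\e^2$, we have
$$\lambda'\int\chi\,\chi_0G_1\,dm=2\int\chi\,\chi_0(hs^2G''+sG'+\gamma G)\,dm+O(\e^{1/2}).$$
Both integrands are bounded by $C\jp s^{-11/2}s^4$, and $\gamma\to\frac34$. An integration by parts gives $\int U\,\cS U=-\int U^2$, and a Beta integral gives $\int(\cS U)^2=\frac{21}{16}\int U^2$. By dominated convergence,
$$\lambda'\to2-\frac32\,\frac{\int U\,\cS U}{\int(\cS U)^2}=\frac{22}7.$$

The largest eigenvalue $\lambda$ is positive, since $\mathcal MG=(p-1)G^p$. We have thus shown that $\e^2\lambda\to e_0$ as $(\e,h)\to0$. We have also shown that, for small $\e$ and $h$, all the other eigenvalues lie in $(-\infty,-\frac14]\cup[3.13,3.16]$.

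\medskip
\emph{Step 5: Conclusion.} Let $j$ be large and $\e_j=(e_0/j)^{1/2}$. For small $h$, the continuous function $\lambda$ is larger than $j+1$ at $\e_j/2$ and smaller than $j-1$ at $2\e_j$. So there is an interval $I\subset[\e_j/2,2\e_j]$ for which item $(ii)$ holds. By \eqref{Gest}, $|p-\frac73|\le C_*/j$ on $I$.

From now on the constants may depend on $j$. Then $g\le C$. By the ODE and Harnack's inequality, $g$ and $\psi$ lie between two positive constants on each bounded interval of $r$, uniformly for small $h$. For large $r$ we have
$$A\jp r^{-k}=\big(k+O(h+r^{-2})\big)\jp r^{-k},\qquad V-\gamma-\lambda<0.$$
So, for the operator $A-\gamma+V-\lambda$, the function $\jp r^{-1}$ is a supersolution and $\jp r^{-j-2}$ is a subsolution. This gives item $(iii)$.

It remains to estimate $g'$. The flux
$$\Psi(s)=s^4(1-h\e^2s^2)^{2b-2}G'(s)=\int_0^s(\e^2\gamma G-G^p)\,dm$$
vanishes at both ends of the range of $s$. Let $c_0$ be a small absolute constant.

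For $s\le c_0/\e$, estimate \eqref{Gest} gives $U/2\le G\le2U$, and $dm$ is comparable to $s^4ds$. With absolute constants, we obtain
$$\Psi(s)\le-\big(c-C(c_0^2+\e^2)\big)\min(s,1)^5\le-\tfrac c2\min(s,1)^5.$$
For $s\ge c_0/\e$, estimate \eqref{Gest} gives $G^{p-1}\le\frac12\e^2\gamma$. Integrating from the other end, we obtain $\Psi(s)\le-\frac12\e^2\gamma\int_s^{s+1}G\,dm$, which is at most a negative constant for bounded $r$. These two bounds give $g'\le-c_Rr$ on $[0,R]$. This proves item $(i)$ and Proposition \ref{steady}.\hfill$\square$

\end{document}
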